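\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\W}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bX}{\mathbf X}
\newcommand{\bc}{\mathbf c}
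\newcommand{\bw}{\mathbf w}
\newcommand{\eb}{\mathsf b}
\newcommand{\eS}{\mathsf S}
\newcommand{\eC}{\mathsf C}
\newcommand{\ee}{\mathsf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Law}{Law}

\title{Crandall--Lions Solutions of Fully Second-order HJB Equations\\
in the Wasserstein Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the value function of a mean field control problem with common noise is the only continuous viscosity solution of its Hamilton--Jacobi--Bellman equation, in the unmodified sense of Crandall and Lions. This removes the strengthened notion of supersolution used in the uniqueness theorem of Bayraktar, Cheung, Ekren, Qiu, Tai, and Zhang. The drift and both volatilities may depend on the state, the control and their joint law. They are only assumed Lipschitz in the state and in the $2$-Wasserstein distance, and they may degenerate. The proof doubles the variables through an entropic optimal coupling. It also compares semicontinuous solutions at every measure of finite entropy, and it allows a minimizing player whose action is common to the population. Two examples show that comparison can fail at Dirac masses for semicontinuous supersolutions, and that it can fail for Lipschitz functions when the minimizing player acts individually.
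\end{abstract}

\section{Introduction}

This paper proves the well-posedness, in the Crandall--Lions sense, of the Hamilton--Jacobi--Bellman (HJB) equation of mean field control with common noise,
\begin{equation}\label{HJB}
\left\{\begin{aligned}
&\partial_tu(t,\mu)+\sup_{\gamma\in\Gamma(\mu)}\bigg\{F(t,\gamma)
+\int\Big[b\cdot\partial_\mu u(t,\mu)(x)+\tfrac12\big(\sigma\sigma^\top+\sigma^0\sigma^{0\top}\big):\nabla_x\partial_\mu u(t,\mu)(x)\Big]d\gamma\\
&\qquad+\frac12\iint\sigma^0(t,x,a,\gamma)\sigma^0(t,y,a',\gamma)^\top:\partial^2_\mu u(t,\mu)(x,y)\,\gamma(dx,da)\gamma(dy,da')\bigg\}=0,\\
&u(T,\mu)=G(\mu),
\end{aligned}\right.
\end{equation}
posed on $[0,T)\times\cP_2(\R^d)$. Here $A$ is the control space, $\Gamma(\mu)$ is the set of laws on $\R^d\times A$ with first marginal $\mu$, and $b,\sigma,\sigma^0$ are evaluated at $(t,x,a,\gamma)$. The symbols $\partial_\mu,\partial_\mu^2$ denote $L$-derivatives \cite{CD}. The equation is degenerate, and it is fully second-order in the terminology of \cite{BCEQTZ}.

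The closest earlier result is that of Bayraktar, Cheung, Ekren, Qiu, Tai, and Zhang \cite{BCEQTZ}, which builds on Cosso, Gozzi, Kharroubi, Pham, and Rosestolato \cite{CGKPR} and on Cheung, Tai, and Qiu \cite{CTQ}. It treats \eqref{HJB} when the volatilities $\sigma(t,x,a)$ and $\sigma^0(t,x)$ are of class $C^{1,2}$, the data are $\W_1$-Lipschitz, the dynamics grow sublinearly and the costs are bounded. Its uniqueness theorem requires a supersolution to be tested against functions on $\cP_2(\R^d\times A)$. As explained in \cite{BCEQTZ} and \cite[Remark 6.2]{CTQ}, the method does not give uniqueness for the standard definition.

We prove uniqueness for the standard definition and drop the restrictions just listed; see Theorem~\ref{thm:main}. The coefficients $b,\sigma,\sigma^0$ are continuous, and Lipschitz in $(x,\gamma)$ for $\W_2$. In particular the common noise may be controlled and may depend on the law. The costs are continuous with quadratic growth. An upper semicontinuous subsolution lies below every continuous supersolution. It lies below a lower semicontinuous supersolution at every measure of finite entropy. The same is true for Isaacs equations in which the minimizing player chooses one action for the whole population. One might hope for comparison between all semicontinuous solutions, or for all Isaacs Hamiltonians. Propositions~\ref{prop:ex1} and~\ref{prop:ex2} show that both statements are false.

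The difficulty is the following. If $u$ is a subsolution and $v$ a supersolution, then a control which is good for $u$ at $\mu$ has to be copied at a nearby measure $\nu$. Copying it through an optimal coupling of $\mu$ and $\nu$ may split the mass at a point, and a smooth test function does not detect this splitting. We use an entropic optimal coupling instead. The copied control is then a Lipschitz feedback, and the entropy grows at a rate that depends only on the Lipschitz constants of the coefficients. The entropic cost is not an admissible test function, so we maximize over an auxiliary law $\Pi$ of a triple $(X,Y,Z)$. The pair $(X,Y)$ pays the entropic cost, and the pair $(Y,Z)$ pays a quadratic cost. The laws of $X$ and $Z$ are tied to mollifications of $\mu$ and $\nu$ through finitely many moments. Thus $u$ and $v$ only meet cylindrical test functions, and the finite-dimensional theorem on sums \cite{CIL} handles the common noise.

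Several ingredients come from earlier work. Moment penalization and negative Sobolev distances were used by Soner and Yan \cite{SY1,SY2}, and mollified measures in \cite{CGKPR}. Entropy penalization was used by Feng and Katsoulakis \cite{FK} and by Daudin and Seeger \cite{DS}. Our commutator estimate is of the type known from degenerate stochastic PDEs \cite{KR}; see also \cite{BEZ}. Steering one system after another along a coupling is in the spirit of the extremal shift of \cite{KS}, and recoupling has recently been applied to convergence rates in \cite{Munoz}.

There are other comparison results for second-order equations. Bayraktar, Ekren, and Zhang \cite{BEZ}, and the same authors with He \cite{BEHZ1}, proved Ishii lemmas for a common noise acting by translations. The paper \cite{BEHZ2} reaches a smooth, bounded, uncontrolled coefficient $\sigma^0(x,\mu)$ in dimension one, by a Lamperti transform. Daudin, Jackson, and Seeger \cite{DJS} allow non-convex Hamiltonians when the idiosyncratic noise is non-degenerate. Zhou, Touzi, and Zhang \cite{ZTZ} cover Lipschitz dynamics as general as ours, and also path dependence. Their equation is posed on the process space and their test functions have a singular part; they point out that their notion is not equivalent to the standard one. Bertucci \cite{Ber} and Bertucci and Lions \cite{BL} define solutions through couplings, which is again a stronger requirement. To our knowledge, uniqueness in the standard sense was open even for the equation of \cite{BCEQTZ}.

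Section 2 sets up the problem. Section 3 constructs the finite-dimensional approximation and the entropic coupling. Section 4 proves existence and uniqueness and gives the two examples. Technical proofs are collected in the Appendix.

\section{Preliminaries}

We write $\cP=\cP_2(\R^d)$, always with the distance $\W_2$. We put $\la\mu,h\ra=\int h\,d\mu$ and $M_2(\mu)=\la\mu,|x|^2\ra$. Matrices carry the Frobenius product $M:M'$ and its norm, and $\|\cdot\|_2$ is the $L^2$ norm of a random variable. Relative entropy is denoted by $\Ent(\cdot|\cdot)$, and $\fg$ is the standard Gaussian law on $\R^d$. The set
\[
\cD:=\{\mu\in\cP:\Ent(\mu|\fg)<\infty\}
\]
is dense in $\cP$. We fix a smooth $\zeta:\R^d\to[0,1]$ with $\zeta=1$ on $\{|x|\le1\}$ and $\zeta=0$ on $\{|x|\ge2\}$.

\subsection{Compactness and Differentiation in the Wasserstein Space}

Let $\psi_r(x)=|x|^2(1-\zeta(x/r))$. Then $|\nabla\psi_r|\le C|x|\one_{|x|>r}$ and $|\nabla^2\psi_r|\le C\one_{|x|>r}$. A sequence $(\mu_j)$ is relatively compact in $\cP$ if and only if $\lim_{r\to\infty}\limsup_j\la\mu_j,\psi_r\ra=0$. Given radii with $r_1\ge1$ and $r_{j+1}\ge2r_j$, set
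\begin{equation}\label{chi}
\chi_m=1+|x|^2+\sum_{j\le m}\psi_{r_j},\qquad\chi=\lim_{m\to\infty}\chi_m .
\end{equation}
Since $\chi(x)/|x|^2\to\infty$, the sublevel sets of $\la\cdot,\chi\ra$ are compact. Conversely, $\la\cdot,\chi\ra$ is bounded on a given compact set if the radii increase fast enough. The next lemma is a variant of the Borwein--Preiss principle \cite{BP} with a linear perturbation. It is proved in the Appendix.

\begin{lemma}\label{lem:var}
Let $E$ be a compact metric space, and let $\Phi:E\times\cP\to\R$ be upper semicontinuous and bounded above. For each $\iota>0$ there is a smooth $\psi$ with $0\le\psi\le\iota|x|^2$, $|\nabla\psi|\le C\iota|x|$ and $|\nabla^2\psi|\le C\iota$ such that $\Phi(e,\mu)-\la\mu,\psi\ra$ attains its maximum.
\end{lemma}

We use the test functions of \cite{BCEQTZ}.

\begin{definition}
A continuous $\varphi:[0,T]\times\cP\to\R$ belongs to $C^{1,2}$ if $\partial_t\varphi$, $\partial_\mu\varphi$, $\nabla_x\partial_\mu\varphi$ and $\partial_\mu^2\varphi$ exist and are jointly continuous, and if $\partial_t\varphi$, $\partial_\mu\varphi/(1+|x|)$, $\nabla_x\partial_\mu\varphi$ and $\partial^2_\mu\varphi$ are bounded. We call $\varphi$ \emph{cylindrical} if $\varphi=\phi(t,\la\mu,h_1\ra,\dots,\la\mu,h_n\ra)$, where $\phi\in C^2$ and each $h_j$ is smooth and constant outside a compact set.
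\end{definition}

A \emph{characteristic} at $\mu$ is a square-integrable random vector $\bX=(X,B,\Sigma,\Sigma^0)$ with $X\sim\mu$, $B\in\R^d$, $\Sigma\in\R^{d\times d'}$ and $\Sigma^0\in\R^{d\times d_0}$. The number $d'$ is arbitrary, and we add zero columns when comparing two characteristics. With $\check\bX$ an independent copy, put
\[
\cL_\bX\varphi=\E\Big[B\cdot\partial_\mu\varphi(X)+\tfrac12(\Sigma\Sigma^\top+\Sigma^0\Sigma^{0\top}):\nabla_x\partial_\mu\varphi(X)+\tfrac12\Sigma^0\check\Sigma^{0\top}:\partial_\mu^2\varphi(X,\check X)\Big].
\]
This depends only on $\mu$ and on the \emph{Eulerian data}
\[
\eb(x)=\E[B|X=x],\quad \eS(x)=\E[\Sigma^0|X=x],\quad
\eC(x)=\E\big[\Sigma\Sigma^\top+(\Sigma^0-\eS(x))(\Sigma^0-\eS(x))^\top\big|X=x\big].
\]
We write $\ee=(\eb,\eS,\eC^{1/2})$. With $\eS_i$ the $i$-th column of $\eS$, define
\begin{equation}\label{AB}
\cA h=\eb\cdot\nabla h+\tfrac12(\eC+\eS\eS^\top):\nabla^2h,\qquad \cB_ih=\eS_i\cdot\nabla h .
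\end{equation}
For a $C^2$ function $\phi$ on a Euclidean space and a tuple of vectors $\bw=(w_0,\dots,w_{d_0})$, let
\[
\fD\phi[\bw]=D\phi\cdot w_0+\tfrac12\sum_{i=1}^{d_0}w_i\cdot D^2\phi\,w_i .
\]
If $\varphi=\phi(\la\mu,h_1\ra,\dots,\la\mu,h_n\ra)$, then $\cL_\bX\varphi=\fD\phi[\bw]$ with $w_0=(\la\mu,\cA h_j\ra)_j$ and $w_i=(\la\mu,\cB_ih_j\ra)_j$. Finally, let $\beta,\beta^0$ be vectors of independent symmetric signs, independent of $\bX$. For cylindrical $\varphi$, Taylor's formula gives, as $\tau\downarrow0$,
\begin{equation}\label{step}
\E\,\varphi\big(\Law(X^\tau|\beta^0)\big)=\varphi(\mu)+\tau\cL_\bX\varphi+o(\tau),
\quad\text{where } X^\tau:=X+\tau B+\sqrt\tau(\Sigma\beta+\Sigma^0\beta^0).
\end{equation}
The same holds for a function of the moments of several characteristics driven by the same $\beta^0$.

\subsection{Problem Formulation}

Let $A,\Theta_1,\Theta_2$ be compact metric spaces. The coefficients
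\[
\bc=(b,\sigma,\sigma^0):[0,T]\times\R^d\times A\times\cP_2(\R^d\times A)\to\R^d\times\R^{d\times d_1}\times\R^{d\times d_0}
\]
and the running cost $F(t,\gamma)$ may also depend on $\theta=(\theta_1,\theta_2)\in\Theta_1\times\Theta_2$. We suppress $\theta$ from the notation.

\begin{assumption}\label{ass}
The functions $\bc$, $F$ and $G$ are continuous in all their variables. There is a constant $K$ such that, for all values of the arguments,
\[
|\bc(t,x,a,\gamma)-\bc(t,x',a,\gamma')|\le K\big(|x-x'|+\W_2(\gamma,\gamma')\big),
\]
and $|F(t,\gamma)|+|G(\mu)|\le K(1+M_2(\mu))$ whenever $\gamma\in\Gamma(\mu)$.
\end{assumption}

This assumption is in force from now on. It implies $|\bc(t,x,a,\gamma)|\le C(1+|x|+M_2(\mu)^{1/2})$ for $\gamma\in\Gamma(\mu)$. Let $\bX^{t,\gamma}=(X,\bc(t,X,\alpha,\gamma))$ with $(X,\alpha)\sim\gamma$, and write $\cL^{t,\gamma}=\cL_{\bX^{t,\gamma}}$. We study
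\begin{equation}\label{HJBI}
\partial_tu+H(t,\mu,u)=0,\quad u(T,\cdot)=G,\qquad
H(t,\mu,\varphi):=\inf_{\theta_1}\sup_{\theta_2}\sup_{\gamma\in\Gamma(\mu)}\big\{F(t,\gamma)+\cL^{t,\gamma}\varphi(t,\cdot)\big\}.
\end{equation}
This is \eqref{HJB} when $\Theta_1$ and $\Theta_2$ are singletons. The sets $\Gamma(\mu)$ are compact, and by gluing they depend continuously on $\mu$. So for $\varphi\in C^{1,2}$ the extrema are attained and $H(\cdot,\cdot,\varphi)$ is continuous.

\begin{definition}\label{def:visc}
An upper semicontinuous $u:[0,T]\times\cP\to\R$ with $u\le C(1+M_2)$ is a \emph{viscosity subsolution} of \eqref{HJBI} if $u(T,\cdot)\le G$ and
\[
\partial_t\varphi(t,\mu)+H(t,\mu,\varphi)\ge0
\]
whenever $\varphi\in C^{1,2}$ and $u-\varphi$ has a global maximum at $(t,\mu)$ with $t<T$. A lower semicontinuous $v$ with $v\ge-C(1+M_2)$ is a \emph{viscosity supersolution} if the reverse inequalities hold, with minima in place of maxima. A \emph{viscosity solution} is both.
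\end{definition}

\begin{remark}
Suppose that $F(t,\gamma)=\int f(t,x,\mu,a)\,d\gamma$, that $\bc$ depends on $\gamma$ only through $\mu$, and that $\sigma^0$ does not depend on $a$. Then the supremum in \eqref{HJB} can be moved inside the first integral, which gives the equation of \cite{BCEQTZ}. The hypotheses of that paper imply Assumption~\ref{ass}. Its sub- and supersolutions are continuous and satisfy Definition~\ref{def:visc}. Hence Theorem~\ref{thm:main} contains its comparison theorem.
\end{remark}

The next lemma, proved in the Appendix, confines the comparison argument to a compact set.

\begin{lemma}\label{lem:coer}
There is a constant $c$, independent of $m$ and of the radii in \eqref{chi}, such that
\begin{equation}\label{lyap}
|\cL^{t,\gamma}\la\cdot,\chi_m\ra|\le c\la\mu,\chi_m\ra\qquad\text{for all }\gamma\in\Gamma(\mu).
\end{equation}
Let $u$ be a subsolution, $v$ a supersolution and $\delta>0$. Put $\vartheta(t)=\delta e^{(c+1)(T-t)}$ and
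\[
u^\delta=u-\vartheta(t)\la\mu,\chi\ra,\qquad v_\delta=v+\vartheta(t)\la\mu,\chi\ra .
\]
Then $u^\delta$ and $-v_\delta$ are bounded above and have compact superlevel sets. Moreover, for cylindrical $\varphi$:
\begin{enumerate}
\item[(1)] if $u^\delta-\varphi$ has no maximum point with $t=T$, then $\partial_t\varphi+H(t,\mu,\varphi)\ge\delta$ at one of its maximum points;
\item[(2)] if $v_\delta-\varphi$ has no minimum point with $t=T$, then $\partial_t\varphi+H(t,\mu,\varphi)\le-\delta$ at one of its minimum points.
\end{enumerate}
\end{lemma}

\subsection{Associated Mean Field Control Problems}

Here $\Theta_1$ and $\Theta_2$ are singletons. Let $W$, $W^0$ and $\mathcal G$ be two Brownian motions and a $\sigma$-field, mutually independent. The initial state $\xi\sim\mu$ is $\mathcal G$-measurable, and $\mathcal G$ also carries a sequence of independent uniform variables, independent of $\xi$. A control on $[t,T]$ is an $A$-valued process $\alpha$ which is progressive for the filtration generated by $\mathcal G$ and the increments of $(W,W^0)$ after $t$. The state solves
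\[
dX_s=b\,ds+\sigma\,dW_s+\sigma^0\,dW^0_s,\qquad X_t=\xi,
\]
with coefficients evaluated at $(s,X_s,\alpha_s,\gamma_s)$, where $\gamma_s=\Law(X_s,\alpha_s|W^0)$. Write $\mu_s$ for the first marginal of $\gamma_s$, and set
\[
J(t,\xi,\alpha)=\E\Big[\int_t^TF(s,\gamma_s)\,ds+G(\mu_T)\Big],\qquad V(t,\mu)=\sup_\alpha J(t,\xi,\alpha).
\]
A \emph{step control} is one that is constant on the intervals of a deterministic partition. The following is standard; see \cite{DPT} for general versions. A short proof is given in the Appendix.

\begin{prop}\label{prop:dpp}
The value $V$ depends on $\xi$ only through $\mu$. It is continuous, $|V|\le C(1+M_2)$, and for $t\le s\le T$,
\[
V(t,\mu)=\sup_{\alpha\ \mathrm{step}}\E\Big[\int_t^sF(r,\gamma_r)\,dr+V(s,\mu_s)\Big].
\]
\end{prop}

\section{Smooth Finite-dimensional Approximations and Entropic Couplings}

In this section $\cK\subset\cP$ is a fixed compact set, on which the constants may depend. All estimates are uniform in $t$, $\theta$, $\mu\in\cK$ and $\gamma\in\Gamma(\mu)$.

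\subsection{Smoothing of Measures and Coefficients}\label{sec:smooth}

Let $p\ge2$, $Q=\{|x|\le2p+2\}$ and $\pi(x)=\zeta(x/p)x$. Let $\rho_0$ be smooth and supported in $\{|x|\le1/p\}$, with $\int\rho_0^2=1$. Fix a point $a_*\in A$. Take $(X_0,\alpha_0)\sim\gamma$ and write $\bX^{t,\gamma}=(X_0,B,\Sigma,\Sigma^0)$. Using independent randomness, we define a position $\wh X$, a label $\ell$, an action $a(\ell)$ and coefficients $\wh\bc(\ell)$.
\begin{itemize}
\item With probability $1-p^{-3}$, let $\wh X$ be $\pi(X_0)$ plus a noise of density $\rho_0^2$. Put $\ell=(X_0,\alpha_0)$, $a(\ell)=\alpha_0$ and, with the derivatives of $\pi$ taken at $X_0$,
\[
\wh\bc(\ell)=\Big(\nabla\pi\,B+\tfrac12(\Sigma\Sigma^\top+\Sigma^0\Sigma^{0\top}):\nabla^2\pi,\ \nabla\pi\,\Sigma,\ \nabla\pi\,\Sigma^0\Big).
\]
\item With probability $p^{-3}$, let $\wh X$ be uniform on $Q$. Put $\ell=\dagger$, $a(\ell)=a_*$ and $\wh\bc(\ell)=0$.
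\end{itemize}
The law $\wh\mu$ of $\wh X$ depends only on $\mu$. The conditional law of $\ell$ given $\wh X=x$ is
\[
q(x,d\ell)=\omega(x,\ell)^2(\gamma+\delta_\dagger)(d\ell),
\]
where
\begin{gather*}
\omega(x,(x_0,a))=\frac{(1-p^{-3})^{1/2}\rho_0(x-\pi(x_0))}{D(x)^{1/2}},\qquad
\omega(x,\dagger)=\big(p^3|Q|D(x)\big)^{-1/2},\\
D(x)=(1-p^{-3})\int\rho_0^2(x-\pi(x_0))\,\mu(dx_0)+(p^3|Q|)^{-1}.
\end{gather*}
The function $\wh\bc$ and each $x$-derivative of $\omega$ are bounded by constants depending on $p$. Also $q(x,\cdot)=\delta_\dagger$ for $|x|\ge2p+1$.

For $\lambda\in\cP(Q)$ and $(X,\ell)\sim\lambda\otimes q$, the vector $(X,\wh\bc(\ell))$ is a characteristic at $\lambda$. Its Eulerian data $(\wh\eb,\wh\eS,\wh\eC)$ do not depend on $\lambda$. They are smooth and vanish for $|x|\ge2p+1$. We write $\wh\ee=(\wh\eb,\wh\eS,\wh\eC^{1/2})$. From now on $\cA$ and $\cB_i$ denote the operators \eqref{AB} built from these data.

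Fix an integer $k$ with $2k>d/2+2$, and let $\|\eta\|=\|(1-\Delta)^{-k}\eta\|_{L^2(\R^d)}$. This norm induces the weak topology on the compact set $\cP(Q)$. Choose an orthonormal basis $(h_j)\subset C_c^\infty$ of the dual space $H^{2k}(\R^d)$, so that $\|\eta\|^2=\sum_j\la\eta,h_j\ra^2$. Put
\[
P_n\eta=(\la\eta,h_j\ra)_{j\le n},\qquad
\bw(\lambda)=\big(P_n\cA^*\lambda,\,P_n\cB_1^*\lambda,\dots,P_n\cB_{d_0}^*\lambda\big).
\]
We have $\la\wh\mu,h_j\ra=\la\mu,\tilde h_j\ra$, where $\tilde h_j$ is smooth and constant outside a compact set. So $\mu\mapsto\phi(P_n\wh\mu)$ is cylindrical for $\phi\in C^2$. The chain rule, which dictated the definition of $\wh\bc$, gives
\begin{equation}\label{chain}
\cL^{t,\gamma}\big[\phi(P_n\wh\mu)\big]=\fD\phi[\bw(\wh\mu)].
\end{equation}
Below, the \emph{double limit} means that first $\|\lambda-\wh\mu\|\to0$ with $\lambda\in\cP(Q)$, and then $p\to\infty$.

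\begin{lemma}\label{lem:smooth}
\begin{enumerate}
\item[(1)] Let $(X,\ell)\sim\lambda\otimes q$ and $\alpha=a(\ell)$. In the double limit,
\[
\W_2(\Law(X,\alpha),\gamma)+\|\wh\bc(\ell)-\bc(t,X,\alpha,\gamma)\|_2\to0 .
\]
\item[(2)] Suppose that the vector $\ee$ of $\bX^{t,\gamma}$ has an $L$-Lipschitz version on $\R^d$. Then $\int|\ee-\wh\ee|^2d\lambda\to0$ in the double limit, uniformly for fixed $L$.
\item[(3)] Fix $p$ and let $\eta$ be the difference of two elements of $\cP(Q)$. Then $|\bw(\lambda)|\le C_p$ on $\cP(Q)$, and
\[
\|\eta\|^2\le|P_n\eta|^2+o(1),\qquad
2P_n\eta\cdot P_n\cA^*\eta+\sum_i|P_n\cB_i^*\eta|^2\le C_p\|\eta\|^2+o(1),
\]
where $o(1)\to0$ uniformly as $n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the event $\{\ell\ne\dagger,\ |X_0|\le p\}$ we have $|\wh X-X_0|\le1/p$ and $\wh\bc(\ell)=(B,\Sigma,\Sigma^0)$. We always have $|\wh\bc(\ell)|\le C(1+|X_0|)$, because $|\nabla\pi|\le C$ and $|\nabla^2\pi|\le Cp^{-1}\one_{|x|\le2p}$. The event $\{\ell=\dagger\}$ contributes $O(p^2\cdot p^{-3})$ to second moments. By uniform integrability on $\cK$,
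\begin{equation}\label{close}
\|(\wh X,\wh\bc(\ell))-\bX^{t,\gamma}\|_2+\mathbb P(a(\ell)\ne\alpha_0)\to0\qquad\text{as }p\to\infty .
\end{equation}

(1) For fixed $p$, we have $\W_2(\lambda,\wh\mu)\to0$ as $\|\lambda-\wh\mu\|\to0$, and $x\mapsto q(x,\cdot)$ is Lipschitz in total variation. So $\lambda\otimes q$ and $\wh\mu\otimes q$ can be coupled in such a way that the positions are close in $L^2$ and the labels agree with probability close to one. Since $\wh\bc$ is bounded, \eqref{close} holds in the double limit with $X$ in place of $\wh X$. To conclude, note that
\[
|\bc(t,X,\alpha,\gamma)-\bc(t,X_0,\alpha_0,\gamma)|\le K|X-X_0|+C(1+|X_0|)\one_{\alpha\ne\alpha_0}.
\]

(2) Write $\wh B$ for the first component of $\wh\bc(\ell)$. Then $\wh\eb(\wh X)=\E[\wh B|\wh X]$. Also $\E[B|\wh X]=\E[\eb(X_0)|\wh X]$, because $\wh X$ and $\alpha_0$ are conditionally independent given $X_0$. Hence
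\[
\|\wh\eb(\wh X)-\eb(\wh X)\|_2\le\|\wh B-B\|_2+L\|\wh X-X_0\|_2\to0 .
\]
The same argument applies to $\eS$. It also applies, in $L^1$, to $\eC+\eS\eS^\top$, whose local Lipschitz constant is at most $C_L(1+|x|)$. Thus $\wh\eC(\wh X)-\eC(\wh X)\to0$ in $L^1$. Nonnegative matrices satisfy $|M^{1/2}-M'^{1/2}|^2\le C|M-M'|$, so $\int|\ee-\wh\ee|^2d\wh\mu\to0$. For fixed $p$ the integrands are equicontinuous on $Q$, so we may replace $\wh\mu$ by $\lambda$.

Item (3) is proved in the Appendix.
\end{proof}

\subsection{Entropic Couplings}

Let $\eps,\eps'>0$ and $R\ge1$, and put $c_R(x,y)=\zeta(x/R)\zeta(y/R)|x-y|^2$. By scaling, $|\nabla c_R|\le C(|x|+|y|)$ and $|\nabla^2c_R|\le C$, uniformly in $R$. For a law $\Pi$ on $Q\times\R^d\times Q$, with marginals $\Pi_1,\Pi_2,\Pi_3,\Pi_{12},\Pi_{23}$, define
\begin{equation}\label{E}
\cE(\Pi)=\frac1\eps\int c_R(x,y)\,d\Pi+\frac1R\Ent(\Pi_{12}|\Pi_1\otimes\fg)+\frac1{\eps'}\int|y-z|^2d\Pi .
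\end{equation}
This functional is nonnegative, and its sublevel sets are weakly compact.

For the rest of this section, let $\phi\in C^2(\R^{2n})$ and suppose that
\begin{equation}\label{min}
\Pi\ \text{ minimizes }\ \cE(\Pi)+\phi(P_n\Pi_1,P_n\Pi_3).
\end{equation}
Let $(X,Y,Z)\sim\Pi$. Gluing $\Pi_{12}$ and $\Pi_{23}$ does not change the value in \eqref{min}, so we assume that $X$ and $Z$ are conditionally independent given $Y$. Let $q$ be the kernel built from $\gamma\in\Gamma(\mu)$. Draw a label $\ell$ from $q(X,\cdot)$, conditionally independently of $(Y,Z)$ given $X$, and put $\alpha=a(\ell)$. Finally, let $\nu\in\cK$ and $s\in[0,T]$.

\begin{lemma}\label{lem:feedback}
The conditional law of $\alpha$ given $Y=y$ has a version $\kappa(y,da)$, defined for all $y\in\R^d$, with the following properties. Put $\gamma'=\nu\otimes\kappa\in\Gamma(\nu)$, and let $\ee'(y)=(\eb',\eS',\eC'^{1/2})(y)$ be the Eulerian data of $\bc(s,y,\cdot,\gamma')$ under $\kappa(y,\cdot)$. Then $\kappa$ is $L$-Lipschitz in total variation and $\ee'$ is $L$-Lipschitz. The constant $L$ depends on $\eps$ and $R$, but not on $\eps',p,n,\phi$ or $\Pi$.
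\end{lemma}

\begin{proof}
Any coupling of $\Pi_1$ and $\Pi_2$ can be glued to $\Pi_{23}$, and
\[
\Ent(\Pi_{12}|\Pi_1\otimes\fg)=\Ent(\Pi_{12}|\Pi_1\otimes\Pi_2)+\Ent(\Pi_2|\fg).
\]
So $\Pi_{12}$ minimizes $\int\tilde c\,d\varpi+\Ent(\varpi|\Pi_1\otimes\Pi_2)$ over all couplings $\varpi$ of $\Pi_1$ and $\Pi_2$, where $\tilde c=Rc_R/\eps$. For a bounded cost, the minimizer of this problem has density $\exp(f_1(x)+f_2(y)-\tilde c(x,y))$ with respect to $\Pi_1\otimes\Pi_2$, for some bounded measurable $f_1,f_2$ \cite{Csi,Nutz}. The law of $X$ given $Y=y$ is therefore $\varrho(y,x)\Pi_1(dx)$, where
\[
\varrho(y,x)=e^{f_1(x)-\tilde c(x,y)}\Big/\int e^{f_1(x')-\tilde c(x',y)}\,\Pi_1(dx') .
\]
Let $\kappa(y,\cdot)$ be the law of $a(\ell)$ under $\varrho(y,x)(\Pi_1\otimes q)(dx,d\ell)$. We have
\[
|\nabla_y\log\varrho|\le2\|\nabla\tilde c\|_\infty\one_{|y|\le2R}.
\]
Hence $y\mapsto\varrho(y,\cdot)^{1/2}$ is a Lipschitz map into the unit sphere of $L^2(\Pi_1\otimes q)$, and it is constant for $|y|\ge2R$. This gives the claim for $\kappa$.

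The coefficients $\bc(s,y,a,\gamma')$ are $K$-Lipschitz in $y$, and bounded by $C(1+R)$ for $|y|\le2R$. So $\eb'$ and $\eS'$ are Lipschitz. For the same reason, the map
\[
y\mapsto\varsigma_y:=\varrho(y,x)^{1/2}\big(\sigma(s,y,a(\ell),\gamma'),\ \sigma^0(s,y,a(\ell),\gamma')-\eS'(y)\big)
\]
is Lipschitz into $L^2(\Pi_1\otimes q)$. Viewing $\varsigma_y$ as a Hilbert--Schmidt operator with values in $\R^d$, we have $\eC'(y)=\varsigma_y\varsigma_y^*$. The Araki--Yamagami inequality \cite{AY},
\[
|(\varsigma\varsigma^*)^{1/2}-(\tilde\varsigma\tilde\varsigma^*)^{1/2}|\le\sqrt2\,\|\varsigma-\tilde\varsigma\|_{\mathrm{HS}},
\]
shows that $\eC'^{1/2}$ is Lipschitz.
\end{proof}

Let $\wh\ee'=(\wh\eb',\wh\eS',\wh\eC'^{1/2})$, $\cA'$, $\cB_i'$ and $\bw'$ be the objects of Section~\ref{sec:smooth} built from $(s,\gamma')$ instead of $(t,\gamma)$. Put
\[
\bc_X=\wh\bc(\ell),\qquad \bc_Y=(B_Y,\Sigma_Y,\Sigma_Y^0)=\bc(s,Y,\alpha,\gamma').
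\]

\begin{lemma}\label{lem:step}
With $C$ independent of $\eps,R,\eps',p$ and $n$,
\[
-\fD\phi\big[\bw(\Pi_1),\bw'(\Pi_3)\big]\le\frac{I_1}\eps+\frac{C(1+\E|Y|^2)}R+\frac{I_2}{\eps'},
\]
where
\begin{align*}
I_1&=\E|X-Y|^2+\E|\bc_X-\bc_Y|^2+C\,\E\big[(|X|^2+|Y|^2+|\bc_X|^2+|\bc_Y|^2)\one_{|X|\vee|Y|>R}\big],\\
I_2&=\E|Y-Z|^2+\E|\ee'(Y)-\wh\ee'(Z)|^2 .
\end{align*}
\end{lemma}

\begin{proof}
\textbf{Step 1. A characteristic for $Z$.} Let $O$ be the orthogonal projection onto the range of $\eC'(Y)$. Let $N=\wh\eC'(Z)^{1/2}\eC'(Y)^{-1/2}$, where the inverse is the pseudo-inverse. Define
\[
B_Z=\wh\eb'(Z),\quad
\Sigma_Z=\big(N\Sigma_Y,\ \wh\eC'(Z)^{1/2}(I_d-O)\big),\quad
\Sigma_Z^0=\wh\eS'(Z)+N\big(\Sigma^0_Y-\eS'(Y)\big).
\]
Given $(Y,Z)$, the action $\alpha$ has law $\kappa(Y,\cdot)$. Therefore $\E[\Sigma_Z^0|Y,Z]=\wh\eS'(Z)$, and the conditional covariance is
\[
N\eC'(Y)N^\top+\wh\eC'(Z)^{1/2}(I_d-O)\wh\eC'(Z)^{1/2}=\wh\eC'(Z).
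\]
So $(Z,B_Z,\Sigma_Z,\Sigma^0_Z)$ is square integrable and has Eulerian data $(\wh\eb',\wh\eS',\wh\eC')$. With $M=\wh\eC'(Z)^{1/2}-\eC'(Y)^{1/2}$, we have $(N-I_d)\eC'(Y)^{1/2}=MO$ and $\wh\eC'(Z)^{1/2}(I_d-O)=M(I_d-O)$. It follows that
\[
\E\big[|\Sigma_Y-\Sigma_Z|^2+|\Sigma_Y^0-\Sigma_Z^0|^2\,\big|\,Y,Z\big]=|\eS'(Y)-\wh\eS'(Z)|^2+|M|^2 .
\]
Since also $\E[B_Y|Y,Z]=\eb'(Y)$, we obtain
\begin{equation}\label{YZ}
\E\big[2(Y-Z)\cdot(B_Y-B_Z)+|\Sigma_Y-\Sigma_Z|^2+|\Sigma_Y^0-\Sigma_Z^0|^2\big]\le I_2 .
\end{equation}

\textbf{Step 2. A competitor.} Define $X^\tau,Y^\tau,Z^\tau$ as in \eqref{step}, with the same signs $(\beta,\beta^0)$, and let $\Pi^\tau$ be their joint law given $\beta^0$. Suppose for now that the coefficients of $Z$ are bounded. The coefficients of $X$ and $Z$ vanish when the position has norm at least $2p+1$. So $X^\tau,Z^\tau\in Q$ for small $\tau$, and $\Pi^\tau$ is a competitor in \eqref{min}. By \eqref{step},
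\[
-\fD\phi\big[\bw(\Pi_1),\bw'(\Pi_3)\big]\le\limsup_{\tau\downarrow0}\tau^{-1}\big(\E\,\cE(\Pi^\tau)-\cE(\Pi)\big).
\]
The derivative at $\tau=0$ of $\E|Y^\tau-Z^\tau|^2$ is the left side of \eqref{YZ}. The derivative of $\E\,c_R(X^\tau,Y^\tau)$ is at most $I_1$. Indeed, $c_R=|x-y|^2$ for $|x|\vee|y|\le R$, and elsewhere we use the bounds on $\nabla c_R$ and $\nabla^2c_R$.

If the coefficients of $Z$ are unbounded, we truncate them first. They enter only through the vectors on the left side above and through the left side of \eqref{YZ}. Both are continuous under $L^2$ convergence, so the truncation can then be removed.

\textbf{Step 3. The entropy.} Given $(X,\ell,\beta,\beta^0)$, the law of $Y$ is $m_X:=\Law(Y|X)$, and $Y^\tau=\mathcal T(Y)$, where
\[
\mathcal T(y)=y+\tau b(s,y,\alpha,\gamma')+\sqrt\tau\big(\sigma(s,y,\alpha,\gamma')\beta+\sigma^0(s,y,\alpha,\gamma')\beta^0\big).
\]
The map $\mathcal T-\mathrm{id}$ is $C\sqrt\tau$-Lipschitz, so $\mathcal T$ is bi-Lipschitz for small $\tau$. The pair $(X^\tau,\beta^0)$ is a function of $(X,\ell,\beta,\beta^0)$. Convexity of the entropy and the change of variables formula give
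\begin{align*}
\E\Ent(\Pi^\tau_{12}|\Pi_1^\tau\otimes\fg)&=\E\Ent\big(\Law(Y^\tau|X^\tau,\beta^0)\big|\fg\big)\le\E\Ent(\mathcal T_\#m_X|\fg)\\
&=\Ent(\Pi_{12}|\Pi_1\otimes\fg)+\E\big[\tfrac12(|Y^\tau|^2-|Y|^2)-\log\det\nabla\mathcal T(Y)\big].
\end{align*}
We have $-\log\det\nabla\mathcal T\le-\operatorname{tr}(\nabla\mathcal T-I_d)+C\tau$. The terms of order $\sqrt\tau$ are linear in the signs and have mean zero. So the last expectation is at most $C\tau(1+\E|Y|^2)$.
\end{proof}

\section{Viscosity Solution Theory}

\subsection{Existence}

\begin{theorem}\label{thm:exist}
Under Assumption~\ref{ass}, the value function $V$ is a viscosity solution of \eqref{HJB}.
\end{theorem}

\begin{proof}
For $\varphi\in C^{1,2}$ and any control, It\^o's formula for conditional laws gives
\[
\E\varphi(s,\mu_s)-\varphi(t,\mu)=\E\int_t^s(\partial_t\varphi+\cL^{r,\gamma_r}\varphi)(r,\mu_r)\,dr .
\]
For bounded integrands this follows from \cite[Vol.~II, Theorem 4.14]{CD}. It extends to square-integrable integrands by truncation, thanks to the bounds in the definition of $C^{1,2}$. Also $\E\W_2^2(\mu_r,\mu)\le C(r-t)$, uniformly over controls.

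Let $V-\varphi$ have a maximum at $(t,\mu)$ with $t<T$. Take an $h^2$-optimal control in Proposition~\ref{prop:dpp}, with $s=t+h$. Then
\[
0\le h+\frac1h\,\E\int_t^{t+h}\big(\partial_t\varphi(r,\mu_r)+H(r,\mu_r,\varphi)\big)\,dr .
\]
The integrand is continuous with quadratic growth, so letting $h\to0$ gives the subsolution inequality.

If $V-\varphi$ has a minimum at $(t,\mu)$, fix $\gamma\in\Gamma(\mu)$ and use a constant control with $(\xi,\alpha)\sim\gamma$. The same computation gives $\partial_t\varphi+F(t,\gamma)+\cL^{t,\gamma}\varphi\le0$. Finally, $V(T,\cdot)=G$.
\end{proof}

\subsection{Uniqueness}

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{ass} holds. Let $u$ be a viscosity subsolution and $v$ a viscosity supersolution of \eqref{HJBI}.
\begin{enumerate}
\item[(1)] For every $(t,\mu)$ and every sequence $\nu_j\in\cD$ converging to $\mu$,
\[
u(t,\mu)\le\liminf_{j\to\infty}v(t,\nu_j).
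\]
In particular $u\le v$ on $[0,T]\times\cD$, and $u\le v$ everywhere if $v$ is continuous.
\item[(2)] If $A$ is a singleton, so that all controls are common to the population, then $u\le v$ everywhere.
\end{enumerate}
Hence \eqref{HJBI} has at most one viscosity solution, and $V$ is the unique viscosity solution of \eqref{HJB}.
\end{theorem}

\begin{proof}
\textbf{Part 1. Proof of (1).} Suppose that the inequality fails at $(t_0,\mu_0)$ for a sequence $(\nu_j)$. Choose the radii in \eqref{chi} so that $\la\cdot,\chi\ra$ is bounded on $\{\mu_0,\nu_1,\nu_2,\dots\}$. After passing to a subsequence, we can fix $\delta,l_0>0$ such that
\[
u^\delta(t_0,\mu_0)-v_\delta(t_0,\nu_j)\ge2l_0\qquad\text{for all }j.
\]

\medskip\noindent\textbf{Step 1A. Construction of the comparison function.} The parameters $1/\eps$, $R$, $1/\eps'$, $p$, $1/\eps''$ and $n$ range over the powers of $2$. With $\eta=\wh\mu-\Pi_1$ and $\eta'=\wh\nu-\Pi_3$, define
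\[
\Phi(t,s,\mu,\nu,\Pi)=u^\delta(t,\mu)-v_\delta(s,\nu)-\cE(\Pi)-\frac{|P_n\eta|^2+|P_n\eta'|^2}{\eps''}-n(t-s)^2 .
\]
This function has compact superlevel sets. Its maximum $M$ is bounded above, uniformly in the parameters. We claim that
\begin{equation}\label{lower}
M\ge l_0\quad\text{for every $\eps$, all large $R$, every $\eps'$, all large $p$, and every $\eps''$ and $n$.}
\end{equation}
Here each threshold depends on the parameters listed before it.

Given $\eps$, take $j$ large and an optimal coupling $(X_0,Y_0')$ of $\mu_0$ and $\nu_j$. Let $X^*$ be a finitely valued function of $X_0$ which is close to $X_0$ in $L^2$. Draw $Y_0$ from $\Law(Y_0'|X^*)$, conditionally independently of $X_0$. Then $Y_0\sim\nu_j$ and
\[
\|X_0-Y_0\|_2\le\W_2(\mu_0,\nu_j)+2\|X_0-X^*\|_2,
\]
so we can arrange that $\E|X_0-Y_0|^2\le\eps l_0/2$. The law of $(X_0,Y_0)$ has a bounded density with respect to $\mu_0\otimes\nu_j$. Since $\nu_j\in\cD$, the number $E_0=\Ent(\Law(X_0,Y_0)|\mu_0\otimes\fg)$ is finite.

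Let $\Pi=\Law(\wh X_0,Y_0,\wh Y_0)$, with independent randomness in the two smoothings. At the point $(t_0,t_0,\mu_0,\nu_j,\Pi)$ we have $\eta=\eta'=0$. By the data processing inequality,
\[
\cE(\Pi)\le\eps^{-1}\E|\wh X_0-Y_0|^2+E_0/R+\eps'^{-1}\E|Y_0-\wh Y_0|^2 .
\]
By \eqref{close}, this is at most $l_0$ for large $R$ and then large $p$. This proves \eqref{lower}.

We always take limits in the order
\[
n\to\infty,\quad\eps''\to0,\quad p\to\infty,\quad\eps'\to0,\quad R\to\infty,\quad\eps\to0 .
\]
To avoid subsequences, each limit is taken along a fixed free ultrafilter on the powers of $2$. A property holds \emph{eventually} if its indicator has iterated limit $1$. We write $o_p(1)$ for a quantity whose absolute value has zero iterated limit in $n,\eps'',p$, eventually in the remaining parameters $(\eps,R,\eps')$. The symbols $o_n(1)$, $o_{\eps''}(1)$, $o_{\eps'}(1)$, $o_R(1)$ and $o_\eps(1)$ are defined in the same way. Thus an $o_p(1)$ term may be multiplied by any constant depending on $(\eps,R,\eps')$. It is also $o_{\eps'}(1)$, $o_R(1)$ and $o_\eps(1)$.

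\medskip\noindent\textbf{Step 1B. Near-maximum points.} Call $(t,s,\mu,\nu,\Pi)$ a \emph{near-maximum point} if $\Phi\ge M-1/n$ there. The estimates below are uniform over such points, and $(X,Y,Z)$ has law $\Pi$.

By \eqref{lower}, eventually $\Phi\ge l_0/2$ at such points. So $\mu$ and $\nu$ lie in a compact set $\cK$ independent of the parameters, and all penalty terms are bounded. In particular $|t-s|=o_n(1)$.

Evaluating $\Phi$ at the same point with $2\eps'$ in place of $\eps'$ gives
\[
\E|Y-Z|^2/\eps'\le2\big(M(2\eps')-M(\eps')\big)+2/n .
\]
The iterated limit of $M$ in $n,\eps'',p$ is monotone in $\eps'$, and it is bounded by \eqref{lower}. So the right side is $o_{\eps'}(1)$. The same argument applies to $\eps$ and $\eps''$. Together with Lemma~\ref{lem:smooth}(3), this gives
\begin{equation}\label{pen}
\frac{\E c_R(X,Y)}\eps=o_\eps(1),\qquad\frac{\E|Y-Z|^2}{\eps'}=o_{\eps'}(1),\qquad\frac{\|\eta\|^2+\|\eta'\|^2}{\eps''}=o_{\eps''}(1).
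\end{equation}
By \eqref{close} and \eqref{pen},
\begin{equation}\label{marg}
\W_2(\Pi_1,\mu)+\W_2(\Pi_3,\nu)=o_p(1),\qquad\W_2(\Pi_2,\nu)=o_{\eps'}(1).
\end{equation}
Second moments are uniformly integrable on $\cK$. Therefore
\begin{equation}\label{tail}
\E\big[(1+|X|^2+|Y|^2)\one_{|X|\vee|Y|>R}\big]=o_R(1),\qquad\text{and so}\qquad\frac{\E|X-Y|^2}\eps=o_\eps(1).
\end{equation}
In particular $|t-s|+\W_2(\mu,\nu)=o_\eps(1)$.

Eventually, every near-maximum point has $t,s<T$. Otherwise there would be a sequence of such points along which $t,s\to T$, and $\mu,\nu$ converge to the same $\bar\mu\in\cK$. Semicontinuity would give $u(T,\bar\mu)-v(T,\bar\mu)\ge l_0/2$, contrary to the terminal conditions.

\medskip\noindent\textbf{Step 1C. The theorem on sums.} For $z_1,\dots,z_4\in\R^n$, define
\begin{gather*}
U_1(t,z_1)=\sup\{u^\delta(t,\mu):P_n\wh\mu=z_1\},\qquad U_2(s,z_2)=\sup\{-v_\delta(s,\nu):P_n\wh\nu=z_2\},\\
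U_3(z_3,z_4)=\sup\{-\cE(\Pi):P_n\Pi_1=z_3,\ P_n\Pi_3=z_4\},\\
\Xi=\big(|z_1-z_3|^2+|z_2-z_4|^2\big)/\eps''+n(t-s)^2 .
\end{gather*}
By compactness of superlevel sets, the $U_i$ are upper semicontinuous, and the suprema are attained when they are finite. We replace each $U_i$ by $U_i\vee(-C_0)$. For $C_0$ large, this changes nothing at points where $U_1+U_2+U_3-\Xi\ge0$. That function has maximum $M$, attained at some $\bar x=(\bar x_1,\bar x_2,\bar x_3)$.

The theorem on sums \cite[Theorem 3.2]{CIL} states that for each $\iota>0$ there are symmetric matrices $N_i$ with
\[
(D_{x_i}\Xi(\bar x),N_i)\in\bar J^{2,+}U_i(\bar x_i),\qquad\operatorname{diag}(N_1,N_2,N_3)\le D^2\Xi+\iota(D^2\Xi)^2 .
\]
Take $\iota$ small and unfold the definition of the closed jets. We obtain points $x_i$, and $C^2$ functions $\phi_i$ such that $U_i-\phi_i$ has a strict global maximum at $x_i$. At $x=(x_1,x_2,x_3)$ we have $U_1+U_2+U_3-\Xi\ge M-1/n$, and
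\begin{equation}\label{sums}
\sum_{i=1}^3\fD\phi_i[\bw_i]\le\fD\Xi[\bw_1,\bw_2,\bw_3]+\frac1n
\end{equation}
for all $\bw_i$ in a bounded set prescribed in advance. We prescribe it using the bound $C_p$ of Lemma~\ref{lem:smooth}(3).

Any choice of maximizers in the definitions of $U_1(x_1)$, $U_2(x_2)$ and $U_3(x_3)$ is a near-maximum point. Its times are therefore less than $T$. Apply Lemma~\ref{lem:coer} to the cylindrical functions $\varphi_1=\phi_1(t,P_n\wh\mu)$ and $-\varphi_2$, where $\varphi_2=\phi_2(s,P_n\wh\nu)$. This yields a near-maximum point $(t,s,\mu,\nu,\Pi)$ over $x$ such that $\Pi$ satisfies \eqref{min} with $\phi=\phi_3$, and
\begin{equation}\label{visc}
\partial_t\varphi_1+H(t,\mu,\varphi_1)\ge\delta,\qquad-\partial_s\varphi_2+H(s,\nu,-\varphi_2)\le-\delta .
\end{equation}

\medskip\noindent\textbf{Step 1D. Choice of the controls.} Choose $\theta_1$ optimal in the second inequality of \eqref{visc}. For this $\theta_1$, choose $\theta_2$ and $\gamma\in\Gamma(\mu)$ optimal in the first. Let $\gamma'\in\Gamma(\nu)$ be given by Lemma~\ref{lem:feedback}, and use $(\theta_2,\gamma')$ in the second inequality. By \eqref{chain},
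\[
2\delta\le F(t,\gamma)-F(s,\gamma')+\fD\phi_1[\bw_1]+\fD\phi_2[\bw_2].
\]
Here $\bw_1$ and $\bw_2$ are $\bw(\wh\mu)$ and $\bw'(\wh\nu)$, each extended by the time component $(1,0,\dots,0)$.

Take $\bw_3=(\bw(\Pi_1),\bw'(\Pi_3))$ in \eqref{sums}. The time derivatives of $\Xi$ cancel, so
\[
\eps''\fD\Xi=2P_n\eta\cdot P_n\cA^*\eta+\sum_i|P_n\cB_i^*\eta|^2+2P_n\eta'\cdot P_n\cA'^*\eta'+\sum_i|P_n\cB_i'^*\eta'|^2 .
\]
By Lemma~\ref{lem:smooth}(3) and \eqref{pen}, $\fD\Xi\le o_{\eps''}(1)$. Lemma~\ref{lem:step} now gives
\begin{equation}\label{final}
2\delta\le F(t,\gamma)-F(s,\gamma')+\frac{I_1}\eps+\frac{C(1+\E|Y|^2)}R+\frac{I_2}{\eps'}+o_{\eps''}(1).
\end{equation}

\medskip\noindent\textbf{Step 1E. The error terms.} By Lemma~\ref{lem:smooth}(1), $\W_2(\Law(X,\alpha),\gamma)=o_p(1)$. We have $\Law(Y,\alpha)=\Pi_2\otimes\kappa$ and $\gamma'=\nu\otimes\kappa$, where $\kappa$ is $L$-Lipschitz in total variation. Since $L$ depends only on $(\eps,R)$, \eqref{marg} gives $\W_2(\Law(Y,\alpha),\gamma')=o_{\eps'}(1)$. Hence
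\begin{equation}\label{gam}
\W_2(\gamma,\gamma')\le\|X-Y\|_2+o_{\eps'}(1).
\end{equation}
As $F$ is uniformly continuous on compact sets, $F(t,\gamma)-F(s,\gamma')=o_\eps(1)$.

Next, Lemma~\ref{lem:smooth}(1) gives $\|\bc_X-\bc(t,X,\alpha,\gamma)\|_2=o_p(1)$. Replacing $t$ by $s$ costs $o_n(1)$, because $X$ takes values in the compact set $Q$. The Lipschitz condition and \eqref{gam} yield
\[
\E|\bc_X-\bc_Y|^2\le C\,\E|X-Y|^2+o_{\eps'}(1).
\]
By linear growth and \eqref{tail}, the last term of $I_1$ is $o_R(1)$. So $I_1/\eps=o_\eps(1)$. The next term in \eqref{final} is $o_R(1)$, by \eqref{marg}.

Finally, Lemma~\ref{lem:feedback} gives
\[
I_2\le(1+2L^2)\,\E|Y-Z|^2+2\int|\ee'-\wh\ee'|^2d\Pi_3 .
\]
The integral is $o_p(1)$, by Lemma~\ref{lem:smooth}(2) applied to $(s,\nu,\gamma')$. By \eqref{pen}, $I_2/\eps'=o_{\eps'}(1)$.

Thus \eqref{final} reads $2\delta\le o_\eps(1)$, a contradiction. This proves (1).

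\medskip\noindent\textbf{Part 2. Proof of (2).} Suppose that $u(t_0,\mu_0)>v(t_0,\mu_0)$. Repeat Part 1 with the entropy term removed from \eqref{E}. The sublevel sets of $\cE$ remain compact. In Step 1A we now take $\nu_j=\mu_0$ and $Y_0=X_0$. The conclusion of Lemma~\ref{lem:feedback} holds with $\kappa\equiv\delta_{a_*}$, and Step 3 of Lemma~\ref{lem:step} is not needed. The rest is unchanged.

A viscosity solution is continuous by definition. So the last assertion follows from (1) and Theorem~\ref{thm:exist}.
\end{proof}

\subsection{Sharpness}

Both examples are first-order equations with $d=1$. We repeatedly use the following fact. Let $\varphi\in C^{1,2}$, let $w$ be bounded and Lipschitz, and put $\mu_h=(\mathrm{id}+hw)_\#\mu$. Then $h\mapsto\varphi(t,\mu_h)$ has derivative $\int w\,\partial_\mu\varphi\,d\mu$ at $h=0$.

The first example satisfies all the hypotheses on the data in \cite{BCEQTZ}. It shows that $\cD$ cannot be replaced by $\cP$ in Theorem~\ref{thm:main}(1).

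\begin{prop}\label{prop:ex1}
Let $A=[-1,1]$, $b=a$, $\sigma=\sigma^0=0$, $F=0$ and $G(\mu)=\iint(|x-y|\wedge1)\,\mu(dx)\mu(dy)$. Define $v(t,\mu)=0$ if $\mu$ is a Dirac mass, and $v(t,\mu)=G(\mu)+2(T-t)$ otherwise. Then $v$ is a bounded viscosity supersolution of \eqref{HJB}, but $V(t,\delta_0)>v(t,\delta_0)$ for $t<T$.
\end{prop}

\begin{proof}
The Dirac masses form a closed set, so $v$ is lower semicontinuous. Also $v(T,\cdot)=G$. Let $w$ be Lipschitz with $|w|\le1$. For small $h>0$ the map $\mathrm{id}+hw$ is injective, so $\mu_h$ is a Dirac mass exactly when $\mu$ is. Since $G(\mu_h)\le G(\mu)+2h$, we get $v(t+h,\mu_h)\le v(t,\mu)$. At a minimum of $v-\varphi$ this gives $\partial_t\varphi+\int w\,\partial_\mu\varphi\,d\mu\le0$. The supremum over $w$ is the required inequality $\partial_t\varphi+\int|\partial_\mu\varphi|\,d\mu\le0$.

On the other hand, the constant control $\alpha=\pm1$, with equal probabilities, gives
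\[
V(t,\delta_0)\ge\tfrac12\min\{2(T-t),1\}>0.\qedhere
\]
\end{proof}

The second example shows that the infimum in \eqref{HJBI} cannot be moved inside the integral. It was suggested by the fact, familiar in information design, that monotone partitions do not give all extreme mean-preserving contractions of a law \cite{KMS}.

\begin{prop}\label{prop:ex2}
Consider the Isaacs equation
\[
\partial_tu+\int\min_{\theta=\pm1/4}\ \max_{|a|\le1}\ a\big(\partial_\mu u(x)-\theta\big)\,\mu(dx)=0,\qquad
u(T,\mu)=G(\mu):=-\frac12\iint|x-y|\,\mu(dx)\mu(dy),
\]
with sub- and supersolutions as in Definition~\ref{def:visc}. It has a $\W_1$-Lipschitz subsolution $u$ and a $\W_1$-Lipschitz supersolution $v$ with $u(t,\delta_0)>v(t,\delta_0)$ for all $t<T$.
\end{prop}

\begin{proof}
The integrand equals $\big||\partial_\mu u|-\frac14\big|$. Define
\[
u(t,\mu)=G(\mu)+\frac{T-t}{16},\qquad
v(t,\mu)=\min\Big\{\E[\xi X]:X\sim\mu,\ \mathbb P(\xi=\tfrac14)=\mathbb P(\xi=-\tfrac14)=\tfrac12\Big\}.
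\]
Both are $\W_1$-Lipschitz, and $u(t,\delta_0)>0=v(t,\delta_0)$ for $t<T$. Below, $X'$ is an independent copy of $X$.

\emph{The function $v$ is a supersolution.} We have $\E[\xi X]=\E[\xi(X-X')]\ge-\frac14\E|X-X'|$, so $v\ge G$. Let $v-\varphi$ have a minimum at $(t,\mu)$ with $t<T$, and let $(X,\xi)$ be optimal for $\mu$. Then $\partial_t\varphi\le0$. For all $Y\in L^2$ and $h\in\R$,
\[
\varphi(t,\Law(X+hY))-\varphi(t,\mu)\le h\,\E[\xi Y].
\]
Hence $\partial_\mu\varphi(X)=\xi$ almost surely, and the integrand vanishes.

\emph{The function $u$ is a subsolution.} Let $u-\varphi$ have a maximum at $(t,\mu)$ with $t<T$. Then $\partial_t\varphi\ge-1/16$. Put $S(x)=\E\operatorname{sign}(x-X')$. For small $|h|$ the map $\mathrm{id}+hw$ is increasing, so $G(\mu_h)=G(\mu)-h\int wS\,d\mu$. Hence $\partial_\mu\varphi=-S$, $\mu$-almost everywhere.

The function $S$ is nondecreasing, so $\{S>0\}$ is an upper half-line or is empty. Let $r=\mu(S\le0)$. By antisymmetry of the sign,
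\[
\int_{S>0}|S|\,d\mu=\int_{S\le0}|S|\,d\mu=r(1-r).
\]
Therefore
\[
\int\big||S|-\tfrac14\big|\,d\mu\ge(1-r)\big|r-\tfrac14\big|+r\big|\tfrac34-r\big| .
\]
The right side is symmetric under $r\mapsto1-r$. For $r\le\frac12$ it is at least $\frac12|r-\frac14|+\frac r4\ge\frac1{16}$. This is the subsolution inequality.
\end{proof}

\begin{remark}
Three questions are not settled here. We do not know whether $\cD$ can be enlarged to all atomless measures. We do not treat unbounded control sets. Finally, Proposition~\ref{prop:ex2} is degenerate, so it does not rule out comparison for individual minimizers under uniformly elliptic idiosyncratic noise; see \cite{DJS} for results in that direction.
\end{remark}

\appendix
\section{Technical Proofs}

\begin{proof}[\textup{\bf Proof of Lemma~\ref{lem:var}}]
Let $\iota_j=\iota2^{-j}$ and $\Phi_0=\Phi$. Given $\Phi_{j-1}$, choose $(e_j,\mu_j)$ with $\Phi_{j-1}(e_j,\mu_j)\ge\sup\Phi_{j-1}-\iota_j^2$. Then choose $R_j\ge j$ such that $\la\mu_i,\psi_{R_j}\ra\le\iota_j$ for all $i\le j$, and put $\Phi_j=\Phi_{j-1}-\iota_j\la\cdot,\psi_{R_j}\ra$.

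The function $\psi=\sum_j\iota_j\psi_{R_j}$ is smooth and satisfies the stated bounds. Let $\Phi_\infty=\Phi-\la\cdot,\psi\ra$. Evaluating at $(e_j,\mu_j)$ gives $\sup\Phi_\infty\ge\sup\Phi_{j-1}-3\iota_j^2$. So if $\Phi_\infty(e,\mu)\ge\sup\Phi_\infty-\iota_j^2$, then
\[
\iota_j\la\mu,\psi_{R_j}\ra\le\Phi_{j-1}(e,\mu)-\Phi_\infty(e,\mu)\le4\iota_j^2 .
\]
Maximizing sequences are therefore relatively compact. Since $\Phi_\infty$ is upper semicontinuous, it attains its maximum.
\end{proof}

\begin{proof}[\textup{\bf Proof of Lemma~\ref{lem:coer}}]
Let $w_m(x)=1+\#\{j\le m:|x|>r_j\}$. Then $|\nabla\chi_m|\le Cw_m|x|$ and $|\nabla^2\chi_m|\le Cw_m$. Since $r_{j+1}\ge2r_j$, we also have $w_m(1+|x|^2)\le4\chi_m$. Both $w_m$ and $|x|^2$ increase with $|x|$, so $\la\mu,w_m\ra M_2(\mu)\le\la\mu,w_m|x|^2\ra$. These bounds and the linear growth of $\bc$ give \eqref{lyap}. The claims on upper bounds and superlevel sets hold because $\chi/|x|^2\to\infty$.

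We prove (1); the proof of (2) is symmetric. On $[0,T]\times[-1,T+1]\times\cP$, consider
\[
\Phi_m(t,s,\mu)=u(t,\mu)-\varphi(t,\mu)-\vartheta(s)\la\mu,\chi_m\ra-m(t-s)^2 .
\]
For all large $m$, we have $u\le C+\frac12\vartheta(s)\la\mu,\chi_m\ra$ with $C$ independent of $m$. By Lemma~\ref{lem:var} with $\iota=1/m$, a perturbation $\Phi_m-\la\mu,\psi^m\ra$ has a maximum point $(t_m,s_m,\mu_m)$. Comparing with a maximum point of $u^\delta-\varphi$ gives
\[
\Phi_m(t_m,s_m,\mu_m)\ge\max(u^\delta-\varphi)-C/m .
\]
So $\la\mu_m,\chi_m\ra+m(t_m-s_m)^2$ is bounded. Since $\chi_m\ge\chi_j\ge j|x|^2$ for $m\ge j$ and $|x|\ge2r_j$, the sequence $(\mu_m)$ is relatively compact. Along a subsequence, $(t_m,s_m,\mu_m)\to(\bar t,\bar t,\bar\mu)$. By semicontinuity and monotone convergence, $(\bar t,\bar\mu)$ maximizes $u^\delta-\varphi$. In particular $\bar t<T$.

For large $m$ we thus have $t_m<T$, and $s_m$ is an interior point. The first-order condition in $s$ reads
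\[
2m(t_m-s_m)=-(c+1)\vartheta(s_m)\la\mu_m,\chi_m\ra .
\]
The function $\varphi+\la\mu,\vartheta(s_m)\chi_m+\psi^m\ra+m(t-s_m)^2$ belongs to $C^{1,2}$, and we use it to test $u$. By \eqref{lyap},
\[
\partial_t\varphi(t_m,\mu_m)+H(t_m,\mu_m,\varphi)\ge\vartheta(s_m)\la\mu_m,\chi_m\ra-C/m\ge\vartheta(s_m)-C/m .
\]
Let $m\to\infty$, and use the continuity of $H$ and $\vartheta(\bar t)\ge\delta$.
\end{proof}

\begin{proof}[\textup{\bf Proof of Proposition~\ref{prop:dpp}}]
The usual Lipschitz estimates bound the second moments of $X$, uniformly in $\alpha$. They show that $X$ is Lipschitz in $\xi$ in $L^2$, uniformly in $(t,\alpha)$. They also show that $X$ is continuous in $\alpha$ for convergence in measure. By \eqref{lyap} and Gronwall's lemma, $\E\chi(X_s)\le C\,\E\chi(\xi)$.

Choose $\chi$ with $\E\chi(\xi)<\infty$. As $r\to\infty$, the event $\{\la\mu_s,\chi\ra>r\}$ contributes arbitrarily little to $\E(1+M_2(\mu_s))$, uniformly in $(s,\alpha)$. Outside this event, $\gamma_s$ lies in a compact set. For $\gamma$ in a compact set, any $\gamma'$ and any $\iota>0$, continuity and quadratic growth give
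\[
|F(s,\gamma)-F(s,\gamma')|\le\iota+C_\iota\W_2^2(\gamma,\gamma'),
\]
and the same holds for $G$. Hence $J$ is jointly continuous in $(\xi,\alpha)$, and its continuity in $\xi$ is uniform in $(t,\alpha)$.

For a partition $\mathsf t=(t_j)$ of $[t,T]$, set $V^{\mathsf t}(T,\cdot)=G$ and
\[
V^{\mathsf t}(t_j,\mu)=\sup_{\gamma\in\Gamma(\mu)}\E\Big[\int_{t_j}^{t_{j+1}}F(r,\gamma_r)\,dr+V^{\mathsf t}(t_{j+1},\mu_{t_{j+1}})\Big].
\]
Here the state and the control start from the joint law $\gamma$, and the control is frozen. By backward induction the expectation is continuous in $\gamma$. So $V^{\mathsf t}(t_j,\cdot)$ is continuous with quadratic growth, and there is a Borel maximizer $\gamma^j(\mu)$.

Conditioning on $W^0$ up to time $t_j$, and using uniqueness in law, shows that $J\le V^{\mathsf t}$ for every step control on $\mathsf t$. Equality holds if $\alpha_{t_j}$ is drawn, with a fresh uniform variable, from the disintegration of $\gamma^j(\mu_{t_j})$ at $X_{t_j}$. So $V^{\mathsf t}$ is the value over step controls on $\mathsf t$, and it satisfies the dynamic programming identity at the points of $\mathsf t$.

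Along nested partitions with mesh tending to zero, step controls are dense for convergence in measure \cite[Section 3.2]{Kry}. So $V^{\mathsf t}\uparrow V$. This proves law invariance, and the identity in the statement follows by monotone convergence. Finally, $V(t,\cdot)$ is continuous uniformly in $t$, by the first part of the proof. The identity and the bound $\E\W_2^2(\mu_s,\mu)\le C(s-t)$ then give continuity in $t$.
\end{proof}

\begin{proof}[\textup{\bf Proof of Lemma~\ref{lem:smooth}(3)}]
The distributions $\lambda$, $\cA^*\lambda$ and $\cB_i^*\lambda$ are supported in $Q$. They are bounded in $H^{-r}$ for some $r\in(d/2+2,2k)$, so they form a relatively compact subset of $H^{-2k}$. This gives the bound on $\bw$, and the uniform convergence of the Parseval sums. Writing $(\cdot,\cdot)$ for the scalar product of $H^{-2k}$, it remains to prove
\begin{equation}\label{comm}
2(\eta,\cA^*\eta)+\sum_i\|\cB_i^*\eta\|^2\le C_p\|\eta\|^2 .
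\end{equation}

Let $\varsigma$ be a smooth vector field supported in $Q$, and put $D_\varsigma\eta=\operatorname{div}(\varsigma\eta)$. We claim that
\begin{equation}\label{comm2}
|(\eta,D_\varsigma\eta)|\le C\|\eta\|^2,\qquad(\eta,D_\varsigma^2\eta)+\|D_\varsigma\eta\|^2\le C\|\eta\|^2,
\end{equation}
where $C$ depends on bounds for finitely many derivatives of $\varsigma$. By density we may assume that $\eta$ is smooth. Write $D=D_\varsigma$, $\Lambda=(1-\Delta)^k$ and $\eta=\Lambda g$. Then
\[
\tilde D:=\Lambda^{-1}D\Lambda=D+Z_0,\qquad Z_0=\Lambda^{-1}[D,\Lambda].
\]
The commutators $[D,\Lambda]$ and $[D,[D,\Lambda]]$ are differential operators of order at most $2k$. So $Z_0$ and $[D,Z_0]=-Z_0^2+\Lambda^{-1}[D,[D,\Lambda]]$ are bounded on $L^2$. Since $D+D^*=\operatorname{div}\varsigma$, the symmetric operator $Z_1=\tilde D+\tilde D^*$ and the commutator $[Z_1,\tilde D]$ are bounded as well. In $L^2$ we have $\la g,\tilde Dg\ra=\frac12\la g,Z_1g\ra$ and
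\[
\la g,\tilde D^2g\ra+\|\tilde Dg\|_{L^2}^2=\la Z_1g,\tilde Dg\ra=\tfrac12\big\la g,(Z_1^2+[Z_1,\tilde D])g\big\ra .
\]
This proves \eqref{comm2}.

The adjoint of $\varsigma\varsigma^\top:\nabla^2$ is $D_\varsigma^2+D_{(\varsigma\cdot\nabla)\varsigma}$, and $\cB_i^*=-D_{\wh\eS_i}$. Writing $\wh\bc=(\wh B,\wh\Sigma,\wh\Sigma^0)$, we have
\[
\wh\eC(x)=\int\varsigma_\ell(x)\varsigma_\ell(x)^\top(\gamma+\delta_\dagger)(d\ell),\qquad
\varsigma_\ell(x)=\omega(x,\ell)\big(\wh\Sigma(\ell),\ \wh\Sigma^0(\ell)-\wh\eS(x)\big).
\]
The columns of $\varsigma_\ell$ are supported in $Q$, and their derivatives are bounded uniformly in $\ell$. Apply the second bound in \eqref{comm2} to the columns of $\wh\eS$ and of $\varsigma_\ell$, discarding the nonnegative term $\|D_\varsigma\eta\|^2$ for the latter. Apply the first bound to $\wh\eb$ and to the remaining first-order terms. Summing gives \eqref{comm}.
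\end{proof}

\end{document}
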